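\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\nc}{\newcommand}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\numberwithin{equation}{section}

\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\mc}{\mathcal}
\nc{\mf}{\mathfrak}
\nc{\mb}{\mathbb}
\nc{\wh}{\widehat}
\nc{\wt}{\widetilde}
\nc{\ov}{\overline}
\nc{\Fq}{{\mathbb F}_q}
\nc{\Oe}{\mathcal O}
\nc{\cE}{\mathcal E}
\nc{\cF}{\mathcal F}
\nc{\cG}{\mathcal G}
\nc{\cA}{\mathcal A}
\nc{\cL}{\mathcal L}
\nc{\cQ}{\mathcal Q}
\nc{\ta}{{}^{\tau}}
\nc{\Gr}{\on{Gr}}
\nc{\Bun}{\on{Bun}}
\nc{\Rad}{\on{Rad}}
\nc{\Hom}{\on{Hom}}
\nc{\Ind}{\on{Ind}}
\nc{\Frob}{\on{Frob}}
\nc{\cusp}{\mathrm{cusp}}
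\nc{\wgt}{\on{wt}}
\nc{\sm}{\smallsetminus}
\nc{\dem}{\noindent{\bf Proof. }}
\nc{\cqfd}{{\ }\hfill$\square$\vskip 1mm}

\begin{document}

\title{Cohomology of stacks of shtukas at irreducible parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We localize the compactly supported cohomology of stacks of shtukas, for a split semisimple group and with $\mb Z_\ell$-coefficients, at an irreducible mod $\ell$ Langlands parameter. For every $\ell\neq p$ and every non-empty level, we prove that the result is concentrated in the middle degree, is free, and satisfies Poincar\'e duality. Thus all torsion in the cohomology is Eisenstein.

We prove the same vanishing and duality above every elliptic $\ell$-adic parameter, at any level.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a finite field $\Fq$ of characteristic $p$ and a curve $X$ over it which is smooth, projective and geometrically connected. Write $F$ for its function field. Fix also a split semisimple group $G$ over $\Fq$.

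Our coefficients come from a finite extension $E$ of $\mb Q_\ell$ in which $q$ is a square, where $\ell\neq p$. We write $\Oe$ for its ring of integers, $\varpi$ for a uniformizer and $\mb F$ for the residue field. The dual group $\wh G$ is taken over $\Oe$.

A finite subscheme $N\subset X$, a finite set $I$ and a representation $W$ of $\wh G^I$ on a finitely generated $\Oe$-module determine a stack of shtukas and a perverse sheaf on it (\cite{Var}, \cite{VLaf}). Let $H^j_{N,I,W}$ be the compactly supported cohomology of the geometric generic fiber. The middle degree is $j=0$. Xue \cite{Xue} constructed these integral groups. She showed that they are finitely generated over a Hecke algebra, that their torsion has bounded order, and that they carry excursion operators. This leaves two questions: in which degrees does the cohomology live, and where is the torsion?

By a parameter we mean a continuous homomorphism $\sigma:\on{Gal}(\ov F/F)\to\wh G(\Omega)$ with $\Omega=\ov{\mb F}$ or $\ov E$. It is \emph{irreducible} if its image lies in no proper parabolic subgroup. Over $\ov E$ these are the elliptic parameters. A parameter defines a prime ideal in the algebra of excursion operators, and $H^j_{N,I,W,\sigma}$ denotes the localization at this ideal.

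Lafforgue and Zhu \cite{LZ} proved a formula of Arthur--Kottwitz type above an elliptic parameter. Their multiplicity space is graded, and their argument does not determine the grading. Zhu's conjectures \cite[Section 4.7]{Zhu} predict that only degree $0$ occurs. When the centralizer of $\sigma$ is the center of $\wh G$, the question reduces formally to automorphic forms \cite[Section 3]{LZ}. When it is larger, there are summands which shtukas without legs do not see. Z. Wang \cite{Wan} proved non-degeneracy of the intersection pairing for $\ell$-adic parameters which are geometrically strongly irreducible, without level structure. For Shimura varieties, the corresponding vanishing with torsion coefficients goes back to Caraiani and Scholze \cite{CS}, under a genericity hypothesis at an auxiliary prime.

In this paper we answer both questions at all irreducible parameters. Let $\theta$ be the Chevalley involution of $\wh G$, and let $W^\vee$ be the twist by $\theta$ of the dual of $W$.

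\begin{thm}\label{thm-A}
(Proved in \ref{proof-AB}.) Let $N\neq\emptyset$ and let $\sigma$ be an irreducible parameter with values in $\wh G(\ov{\mb F})$. For all $I$ and $W$,
$$H^j_{N,I,W,\sigma}=0\qquad\text{for }j\neq0 .$$
If $W$ is free over $\Oe$, then $H^0_{N,I,W,\sigma}$ is free of finite rank over $\Oe$, and its Poincar\'e pairing with $H^0_{N,I,W^\vee,\theta\circ\sigma}$ is perfect.
\end{thm}

There is no condition on $\ell$, on $p$, on the depth of the level or on the size of the image of $\sigma$, and no genericity hypothesis. The condition $N\neq\emptyset$ ensures that automorphism groups of shtukas have order prime to $\ell$.

\begin{cor}\label{cor-A}
Let $N\neq\emptyset$. Every mod $\ell$ parameter occurring in the torsion of $H^j_{N,I,W}$, with $W$ free, is reducible. Every irreducible mod $\ell$ parameter occurring in some $H^j_{N,I,W}$ lifts to an $\ell$-adic parameter occurring in cuspidal cohomology of degree $0$ and level $N$.
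\end{cor}

\begin{thm}\label{thm-B}
(Proved in \ref{proof-AB}.) Let $\sigma$ be an elliptic $\ell$-adic parameter, with arbitrary reduction. For all $N$, $I$ and $W$, the space $H^j_{N,I,W,\sigma}$ vanishes for $j\neq0$. For $j=0$ its Poincar\'e pairing with $H^0_{N,I,W^\vee,\theta\circ\sigma}$ is perfect.
\end{thm}

So the multiplicity space of \cite{LZ} sits in degree $0$, as predicted. We prove no vanishing at reducible parameters.

The main difficulty is that stacks of shtukas are far from proper. We now describe how each section deals with this.

Section 1 collects what we need from \cite{Xue} and draws two formal consequences.

In Section 2 we compactify truncated stacks of $G$-shtukas without level (Theorem \ref{thm-proper}). For $GL_r$ such compactifications are due to Drinfeld \cite{Dri}, L. Lafforgue \cite{LLaf}, Ngo Dac \cite{ND}, and Ngo Dac and Varshavsky \cite{NDV}. We use the Vinberg degeneration of $\Bun_G$, introduced by Drinfeld and studied in \cite{Sch}, and a numerical stability condition in the spirit of \cite{ND} and \cite{Hei}.

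In Section 3 we study the cohomology of the boundary at arbitrary level. We do not compute it. We show only that the rational points of the center of a Levi subgroup act unipotently on it. This gives a relation between Hecke operators at two different places, with an exponent independent of the level (Theorem \ref{thm-boundary}).

In Section 4 we prove

\begin{thm}
(Theorem \ref{thm-rad}.) Let $N\neq\emptyset$. With coefficients in $\mb F$ or $E$, the radical of the Poincar\'e pairing vanishes after localization at an irreducible parameter.
\end{thm}

The relation of Section 3 says that Hecke eigenvalues on the boundary detect a character of the id\`ele class group. We deform this character by adding tame ramification at many places. Deformations of an irreducible parameter cannot follow it, and this contradicts the boundedness of the cohomological degrees. The auxiliary places and the depth argument are borrowed from the method of Taylor--Wiles and Calegari--Geraghty \cite{CG}, but no Selmer group appears.

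In Section 5 we deduce the vanishing from Artin's theorem. Quasi-affineness is used in place of affineness, as Haastert \cite{Haa} did for Deligne--Lusztig varieties. The idea of exploiting a uniform bound on the amplitude comes from the theory of tempered objects in geometric Langlands \cite{Ber}.

\subsection*{Notations and conventions}

\sssec{}
Fix $T\subset B\subset G$, with simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\omega_i$ and Weyl group $\mathsf W$. The half sums of positive roots and coroots are $\rho$ and $\rho^\vee$. For $J\subset\{1,\dots,r\}$, let $P_J=MU$ be the standard parabolic subgroup whose Levi subgroup has simple roots $\alpha_j$, $j\notin J$. Its opposite is $P^-=MU^-$. Fix a faithful representation $V_0$ of $G$. It defines an invariant scalar product $(\ ,\ )$ on $X_*(T)_{\mb R}$.

\sssec{}
For a bundle $\cE$ on $X\times S$, we write $\ta\cE$ for its pullback by $\on{Id}\times\Frob_S$. Functors on sheaves are derived. Compactly supported cohomology of a stack locally of finite type means the inductive limit over its quasi-compact open substacks. When only \'etale sheaves are involved, we freely pass to reductions and perfections.

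\sssec{}\label{conv-irr}
We use the following facts (\cite{Ric}, \cite{BMR}). The tuples in $\wh G^n$ which generate an irreducible subgroup are exactly the points with closed orbit and finite stabilizer for conjugation. The Zariski closure of an irreducible subgroup is reductive with finite center, so its commutator subgroup has finite index.

\tableofcontents

\section{Cohomology groups and excursion operators}

\subsection{Reminders}

\sssec{}
Let $k=\ov F$ and let $x\in X(k)$ be the geometric generic point. By \cite[Section 8.1]{Xue} and fusion, $H^j_{N,I,W}$ with its Hecke and excursion operators depends only on the restriction of $W$ to the diagonal $\wh G$. So we put one leg at $x$ and write $H^j_W$. Until \ref{proof-AB} we assume $N\neq\emptyset$.

Let $Y$ be the stack over $k$ classifying a $G$-bundle $\cE$, a modification $\cE'\dashrightarrow\cE$ at $x$, and an isomorphism $\phi:\ta\cE\to\cE'$. The modification is bounded by a fixed finite union of Schubert varieties, large enough to support the perverse sheaf $\cF_W$ attached to $W$. Put $d=\dim Y$, and let $Y_N\to Y$ be the cover of level $N$. An automorphism of a bundle which is trivial at one point is unipotent. Hence the stabilizers of $Y_N$ are $p$-groups.

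\sssec{}\label{facts}
Let $\Gamma=\on{Weil}(\ov F/F)$. We use the following results.

(a) (\cite[Sections 3 and 5]{Xue}.) The module $H^j_W$ is finitely generated over the spherical Hecke algebra at any place outside $N$, and its torsion has bounded order. The common kernel $H^{j,\cusp}_W$ of the constant term morphisms is finitely generated over $\Oe$.

(b) (\cite[Section 8]{Xue}, \cite{LZ}; compare \cite[Section 7.3]{Xue}.) The group $\Gamma^I$ acts continuously on $H^j_{N,I,W}$ and commutes with the Hecke operators. Hence, for $\gamma\in\Gamma^n$, a map $\xi:W\to\Oe[\wh G^n]\otimes W'$ which is equivariant for conjugation induces
$$\Theta_\gamma(\xi):H^j_W\to H^j_{W'} .$$
This is linear in $\xi$, respects composition, and extends the functoriality in $W$. An invariant function $f$ on $\wh G^n$ gives the excursion operator $f(\gamma)$. These operators commute, are compatible with substitution of words, and commute with the constant term morphisms.

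(c) (\cite[Proposition 6.2, Lemme 10.2]{VLaf}, \cite[Section 7.2]{Xue}, \cite{Xue2}.) For a place $v$ outside $N$ and an $\Oe$-free representation $V$, the operator $\on{tr}_V(\Frob_v)$ is the Hecke operator at $v$ attached to $V$.

(d) (\cite{MV}, \cite[Sections 5 and 9]{VLaf}.) Suppose that $W$ is free over $\Oe$ or over $\Oe_s=\Oe/\varpi^s$. The Verdier dual of $\cF_W$ is $\cF_{W^\vee}$, so there is a pairing between $H^j_W$ and $H^{-j}_{W^\vee}$. The transpose of $f(\gamma)$ is $(f\circ\theta)(\gamma)$. More precisely, $f(\gamma)$ is a composite of functoriality, fusion, specialization, Galois and partial Frobenius maps. Each of these is defined in the derived category and is compatible there with the pairing.

We denote by $\Rad^j_W\subset H^j_W$ the left kernel of the pairing.

\sssec{}\label{coeff}
We need more general coefficients. Suppose that $W$ is free over $\Oe_s$. Let $\Lambda$ be a finite commutative $\Oe_s$-algebra, $Q$ a finite set of places outside $N$, and $G_Q=\prod_{w\in Q}G(k_w)$, where $k_w$ is the residue field. A finite $\Lambda[G_Q]$-module $L$ defines a local system on $Y_N$. Put
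$$H^j_W(L)=H^j_c(Y_N,\cF_W\otimes L).$$
It vanishes for $|j|>d$. The ordinary cohomology $H^j(Y_N,\cF_W\otimes L)$ is the $\Oe_s$-dual of $H^{-j}_{W^\vee}(L^\vee)$. The radical $\Rad^j_W(L)$ is the kernel of the map to ordinary cohomology.

Resolve $L$ by free $\Oe_s[G_Q]$-modules. This gives a filtration of $H^j_W(L)$ with at most $2d+1$ steps, whose graded pieces are subquotients of finite sums of cohomology groups of level $N+Q$. The same holds with several legs. So finite generation over a Hecke algebra and bijectivity of specialization persist. The form of Drinfeld's lemma in \cite[Section 8.2]{Xue} then gives the action of $\Gamma^I$ and the excursion operators. The two operators in (c) agree on the graded pieces. Therefore their differences generate an ideal whose $(2d+1)$-th power kills $H^j_W(L)$.

On each of these modules the geometric part of $\Gamma^I$ acts through a finite quotient, because an open subgroup fixes a finite set of generators over the Hecke algebra.

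\subsection{Localization at an irreducible parameter}

\sssec{}\label{def-e}
Let $\sigma$ be irreducible. Choose $\gamma_1,\dots,\gamma_n\in\Gamma$ whose images generate an irreducible subgroup. This is possible because flag varieties are noetherian. The reducible tuples form a closed invariant subset of $\wh G^n$ over $\Oe$. By \ref{conv-irr} and \cite{Ses}, there is
$$e\in\Oe[\wh G^n]^{\wh G}$$
which vanishes on this subset and not at $(\sigma(\gamma_i))_i$. We also write $e$ for the operator $e(\gamma_1,\dots,\gamma_n)$. It is invertible on every localization at $\sigma$.

\begin{lem}\label{lem-finite}
We have $eH^j_W\subset H^{j,\cusp}_W$. In the setting of \ref{coeff}, the image of $e^{2d+1}$ on $H^j_W(L)$ is finite.
\end{lem}

\dem
The function $e$ vanishes on $\wh M^n$ for every proper Levi subgroup $M$, so it acts by zero on the targets of the constant term morphisms. This gives the first claim. By \ref{facts}(a), $e$ then has finite image on each graded piece of the filtration of \ref{coeff}.
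\cqfd

Thus $H^j_{W,\sigma}$ is a direct summand of $H^{j,\cusp}_W$ if $\Omega=\ov{\mb F}$, and of $H^{j,\cusp}_W\otimes E$ if $\Omega=\ov E$.

\begin{lem}\label{lem-exact}
Let $W$ range over the representations of $\wh G$ over $\mb F$ if $\Omega=\ov{\mb F}$, and over $E$ if $\Omega=\ov E$. Each functor $W\mapsto H^j_{W,\sigma}$ is exact, and all but finitely many of them are zero.
\end{lem}

\dem
We may extend scalars to $\Omega$. The scheme-theoretic centralizer of an irreducible tuple is finite. It contains no unipotent element other than $1$, and its Lie algebra contains no nonzero nilpotent element. Otherwise the tuple would lie in the canonical parabolic subgroup of that element \cite{Kem}. In characteristic $\ell$ it therefore contains neither $\mb Z/\ell$ nor $\alpha_\ell$. So it is linearly reductive.

Let $\mc U\subset\wh G^n$ be the affine open set $e\neq0$. By \cite[Theorem 3.2]{AOV} the stack $[\mc U/\wh G]$ is tame. Hence taking invariants is exact on equivariant quasi-coherent sheaves over $\mc U$. In particular every short exact sequence of representations splits equivariantly over $\mc U$. Applying $\Theta_\gamma$ to a splitting proves exactness.

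Let $S$ be the centralizer of $(\sigma(\gamma_i))_i$, and let $W_0$ be a representation containing all irreducible representations of $S$. Any $W$ is a direct summand of some $W_0^m$ as a representation of $S$. The inclusion and the projection extend from the closed orbit to equivariant maps over $\mc U$. The determinant of their composite is an invariant function with value $1$ at $\sigma$. So $H^j_{W,\sigma}$ is a direct summand of $(H^j_{W_0,\sigma})^m$, which vanishes for large $|j|$.
\cqfd

\section{Compactification of truncated stacks of shtukas}

This section is geometric. Its aim is Corollary \ref{cor-rad}, which says that the radical comes from an arbitrarily deep part of a boundary. The symbol $O(1)$ denotes a quantity bounded in terms of $X$, $G$ and the bound defining $Y$.

\subsection{Degenerate shtukas}

\sssec{}\label{vinberg}
Choose cocharacters $\lambda_1,\dots,\lambda_r$ of $T$, divisible by $q-1$, such that $\lambda_i$ is a positive multiple of the $i$-th fundamental coweight. Choose $m_0>0$ such that the $\chi_i=m_0\omega_i$ are characters of $T$, and let $V_i$ be the Weyl module of highest weight $\chi_i$. Put $A=\mb A^r\supset A^\circ=\mb G_m^r$ and $\lambda(t)=\prod\lambda_i(t_i)$.

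Let $\mb V\to A$ be the base change of the Vinberg monoid along $t\mapsto(\alpha_i(\lambda(t)))_i$. It has the following properties (\cite{Vin}, \cite{Rit}, \cite[Appendix D]{DG}).

(V1) It is affine, with an action of $G\times G\times A^\circ$. Over $A^\circ$ it is $G\times A^\circ$, with $A^\circ$ acting on the second factor. The maps $\phi=(g,t)\mapsto\phi_i=\chi_i(\lambda(t))\,g\in\on{End}(V_i)$ extend to a finite morphism $\mb V\to A\times\prod\on{End}(V_i)$. We let $\mb V^0$ be the open set where no $\phi_i$ vanishes.

(V2) The section $\mf s(t)=\lambda(t)^{-1}$ extends to $A\to\mb V^0$, and the map $(g,g',t)\mapsto g\,\mf s(t)\,g'^{-1}$ is smooth and onto $\mb V^0$. The stabilizer $\wt G\subset G\times G\times A$ of $\mf s$ is smooth over $A$. We say that $t$ has \emph{type} $P=P_J$ if $J=\{i:t_i=0\}$. Then $\wt G_t=P\times_MP^-$, up to conjugation by $T\times T$.

\begin{defi}
A \emph{degenerate shtuka} over $S$ consists of $t\in A(S)$, a modification $\cE'\dashrightarrow\cE$ bounded as for $Y$, and a section $\phi:\ta\cE\Rightarrow\cE'$ of the twist of $\mb V_t$ by $(\cE',\ta\cE)$. We require $\phi$ to lie in $\mb V^0$ at the generic point of each fiber of $X\times S\to S$. Let $\ov Y$ be the quotient by $A^\circ$ of the stack of degenerate shtukas.
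\end{defi}

The stack $\ov Y$ is of finite type over $\Bun_G$. The locus $t\in A^\circ$ is $Y$. We write $\jmath:Y\to\ov Y$ for the inclusion, and use the same letter for similar inclusions.

\sssec{}\label{points}
Consider a geometric point of type $P=P_J$. The section $\phi$ determines a reduction of $\cE'$ to $P$ and a reduction of $\ta\cE$ to $P^-$. Both transport to $\cE$. We get $M$-bundles $\cE'_M$, $\cE_M$ and $\cE^-_M$. In local trivializations adapted to the reductions we have $\phi=\phi_M\,\mf s(t)$, with a generic isomorphism $\phi_M:\ta\cE^-_M\dashrightarrow\cE'_M$. The reductions and $\phi_M$ determine $\phi$. Whether $\phi$ is regular depends only on $\phi_M$.

For $i\in J$, let $\cL'_i$, $\cL_i$ and $\cQ_i$ be the line bundles obtained from the three $M$-bundles by $\chi_i$. Then $\phi_i$ factors as
$$\ta V_i(\cE)\twoheadrightarrow\ta\cQ_i\to\cL'_i\subset V_i(\cE').$$
Let $D_i$ be the divisor of the middle map. The point is \emph{transversal} if the two reductions of $\cE$ are generically opposite. This means that the maps $\cL_i\to\cQ_i$ are nonzero, and we let $D'_i$ be their divisors. Since $\deg\ta\cQ_i=\deg\cQ_i$,
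$$\deg D_i+\deg D'_i=\deg\cL'_i-\deg\cL_i=O(1).$$

Let $V_j^{\rm top}\subset V_j$ be the $M$-submodule which is the image of $\mf s(t)$. The generic isomorphisms $\phi_M$ and $\cE_M\dashrightarrow\cE_M^-$ are regular on every $V_j^{\rm top}$. So their relative position $\nu$ at any point of $X$ satisfies $\langle w\chi_j,\nu\rangle\geq0$ for all $j$ and all $w$ in the Weyl group of $M$. The sum over $w$ is a fixed linear combination of the multiplicities of the $D_i$, respectively the $D_i'$. Hence both are bounded modifications, and they are isomorphisms outside these divisors.

A transversal point is \emph{good} at a place $v$ if no $D_i$ or $D'_i$ meets $v$. There is an integer $h=O(1)$ such that every transversal point is good at all places but at most $h$.

\begin{defi}
Let $d_j(\cE)$ be the largest degree of a line subbundle of $V_j(\cE)$. A point of type $P_J$ is \emph{$c$-deep} if it is transversal and
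$$2\deg\cQ_i+\sum_{j\neq i}\langle\alpha_i,\alpha_j^\vee\rangle\,d_j(\cE)>c\qquad\text{for all }i\in J .$$
\end{defi}

Under specialization within $t_i=0$, the degree of $\cQ_i$ can only drop and $d_j$ can only rise. Transversality means that the maps $\phi_i\circ\ta\phi_i$ are nonzero, which is an open condition. So the $c$-deep points form an open substack $\ov Y(c)\supset Y$.

\sssec{}\label{deep}
By reduction theory \cite{Har}, $\cE_M$ has a Borel reduction whose degree $\nu$ satisfies $\alpha_j(\nu)\geq-O(1)$ for $j\notin J$. We have $\chi_j(\nu)\leq d_j(\cE)$ for all $j$. At a $c$-deep point it follows that $m_0\alpha_i(\nu)\geq c-O(1)$ for $i\in J$. So every root of $U$ is large on $\nu$. The same holds for $\cE_M^-$, which is a bounded modification of $\cE_M$.

Consequently, given an effective divisor $N''$, for $c$ large every $c$-deep point satisfies
\begin{equation}\label{eq-H1}
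H^1\big(X,(\mf g/\mf p^-)_{\ta\cE}(-N'')\big)=0 .
\end{equation}
Moreover the twist of $U^-$ by $\ta\cE_M^-$ is an iterated extension of line bundles of negative degree.

\subsection{Semistability and properness}

\sssec{}
A \emph{filtration} of a geometric point is a Borel reduction of $\cE$, of degree $\nu$ say, together with a dominant $\eta\in X_*(T)_{\mb R}$. We denote it by $\eta$, and call that cocharacter its type. It defines decreasing filtrations $V^{\geq n}$ on the associated vector bundles. Put $\deg\eta=(\eta,\nu)$. Let $\wgt_i(\eta)$ be the least $w$ such that, at the generic point,
$$\phi_i(\ta V_i^{\geq n})\subset V_i^{\geq qn-w}\qquad\text{for all }n.$$

Let $\mathbf a=(a_1,\dots,a_r)$ be positive real numbers such that $1,a_1,\dots,a_r$ are linearly independent over $\mb Q$. The point is \emph{semistable} if
\begin{equation}\label{eq-ss}
\deg\eta\leq\sum_ia_i\wgt_i(\eta)\qquad\text{for every filtration }\eta .
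\end{equation}
Let $Y_{\mathbf a}$ be the semistable locus in $Y$.

\begin{thm}\label{thm-proper}
(a) The semistable locus in $\ov Y$ is open and quasi-compact.

(b) Given $c$ and a quasi-compact open $Y'\subset Y$, if all $a_i$ are large then $Y'\subset Y_{\mathbf a}$ and every semistable point is $c$-deep.

(c) The closure $\ov Y_{\mathbf a}$ of $Y_{\mathbf a}$ in the semistable locus is proper over $k$.
\end{thm}

\sssec{}\label{strict}
We begin with two remarks. For a fixed Borel reduction, $\wgt_i$ is a maximum of linear forms $q\mu-\mu'$, with $\mu,\mu'$ weights of $V_i$. So there is one rational fan on whose cones all the $\wgt_i$ are always linear. It suffices to check \eqref{eq-ss} on the generators of its rays, which we call the \emph{test types}.

Next, at a semistable point \eqref{eq-ss} is strict for $\eta\neq0$. It is enough to see this for integral $\eta$. Equality would force all $\wgt_i(\eta)$ to vanish. By (V1), $\phi$ would then have a limit in $\mb V^0$ under the cocharacter $(\eta,q\eta)$. The limit is fixed by this cocharacter. By (V2), $\eta$ and $q\eta$ are then conjugate, so $\eta=0$.

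\sssec{Proof of (a)}
Semistability bounds the degrees of all filtrations of test type, so semistable bundles form a bounded family. On a quasi-compact open set, the destabilizing filtrations of test type have bounded degree. They are parametrized by finitely many projective schemes of Pl\"ucker line subsheaves. The conditions $\wgt_i\leq w$ are closed there, and saturation increases the degree. So the unstable locus is closed.

\sssec{Proof of (b)}
If $\phi_i$ is generically injective, then $\wgt_i(\eta)\geq(q-1)\langle\chi_i,\eta\rangle$, as one sees on the top step of the filtration. This gives $Y'\subset Y_{\mathbf a}$.

Define $\nu_{\mathbf a}$ by $(\nu_{\mathbf a},\eta)=(q-1)\sum_ja_j\langle\chi_j,\eta\rangle$. Then $\alpha_j(\nu_{\mathbf a})$ is a positive multiple of $a_j$. Take a semistable point of type $P_J$, and let $\nu$ be as in \ref{deep}.

Let $i\in J$. The reductions to $P$ and $P^-$ give filtrations $\eta^+$ and $\eta^-$, attached to $\lambda_i$ and $-\lambda_i$. Each $\phi_j$ has image in the top step of $\eta^+$ and factors through the bottom quotient of $\eta^-$. Hence
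$$\wgt_j(\eta^\pm)\leq\pm(q-1)\langle\chi_j,\lambda_i\rangle .$$
If $\cL_i\to\cQ_i$ is zero, the inequality for $\wgt_i(\eta^+)$ is strict. Then \eqref{eq-ss} gives $\deg\eta^++\deg\eta^-\leq-a_i$. But this sum is a fixed positive multiple of $\deg\cL_i-\deg\cQ_i\geq-O(1)$. So the point is transversal. The same inequalities give
\begin{equation}\label{eq-pin}
\omega_i(\nu_{\mathbf a})-O(1)\leq\omega_i(\nu)\leq\omega_i(\nu_{\mathbf a})\qquad(i\in J).
\end{equation}

Now let $j\notin J$ and suppose that $\alpha_j(\nu)$ is large. The highest weight line in $V_j^{\rm top}(\cE_M)$ then has much larger degree than the other graded lines. The map $\phi_j$ restricts to a generic isomorphism $\ta V_j^{\rm top}(\cE_M)\dashrightarrow V_j^{\rm top}(\cE_M)$ with a bounded pole, so it preserves this line. Thus $\phi$ preserves the filtration of type $\lambda_j$ given by our Borel reduction. Its weights $\wgt_{j'}$ are at most $(q-1)\langle\chi_{j'},\lambda_j\rangle$, and \eqref{eq-ss} gives $\omega_j(\nu)\leq\omega_j(\nu_{\mathbf a})$.

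Let $\epsilon$ be the maximum over all $j$ of $\omega_j(\nu-\nu_{\mathbf a})/\omega_j(\rho^\vee)$. If it is attained at $j$, the signs of the Cartan matrix give $\alpha_j(\nu-\nu_{\mathbf a}-\epsilon\rho^\vee)\geq0$. If $\epsilon>0$, then $\alpha_j(\nu)$ is large, and we contradict \eqref{eq-pin} or the last paragraph. So $\omega_j(\nu)\leq\omega_j(\nu_{\mathbf a})$ for all $j$.

With \eqref{eq-pin} this gives $\alpha_i(\nu)\geq\alpha_i(\nu_{\mathbf a})-O(1)$ for $i\in J$. In particular $\nu$ is dominant up to $O(1)$, so $d_j(\cE)=\chi_j(\nu)+O(1)$. Hence the point is $c$-deep.

\sssec{Proof of (c): uniqueness}
We use the valuative criteria with generic point in the dense open set $Y_{\mathbf a}$ \cite[Tags 0E95 and 0CQM]{Sta}. Let $y\in Y_{\mathbf a}(K)$, where $K\supset k$ is a valued field. We may assume that $K$ is complete and algebraically closed with value group $\mb R$. Let $R$ be its valuation ring.

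Call \emph{lattice} an extension of $\cE$ to $X_R$. By purity \cite{GL}, lattices correspond to extensions over the valuation ring of $X_R$ at the generic point of the special fiber. By the Cartan decomposition over this ring, a lattice determines $t\in A(R)$, unique up to $A^\circ(R)$, for which $\phi$ lies in $\mb V^0$ at that point. Then $\phi$ is regular on $X_R$ because $\mb V$ is affine. The bundle $\cE'$ extends because Schubert varieties are proper. So lattices correspond to the extensions of $y$ to $\ov Y(R)$.

For a lattice $b$, let $\on{ht}(b)$ be the logarithm of the norm of a fixed generator of $\det R\Gamma(X_K,V_0(\cE))$. Let $\|\phi_i\|_b$ be the Gauss norm of the map induced on $V_i$ by the isomorphism $\phi$ of $y$. Put
$$f(b)=\on{ht}(b)+\sum_ia_i\log\|\phi_i\|_b .$$

Any two lattices are joined by a segment $b(s)$. It is obtained by choosing a real cocharacter $\eta$ in a trivialization of $b=b(0)$, and rescaling the part of weight $n$ by an element of absolute value $\exp(ns)$. The cocharacter induces a filtration of the special fiber, and every filtration arises in this way. The reduction of the special fiber lifts modulo some element of the maximal ideal of $R$. So for small $s>0$ the lattice $b(s)$ is an elementary modification in the sense of Langton \cite{Lan}, and its special fiber is the graded bundle of $\eta$. Riemann--Roch for the graded pieces, and the effect of rescaling on the matrix of $\phi_i$, give
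\begin{equation}\label{eq-slope}
f(b(s))=f(b)+s\Big(\sum_ia_i\wgt_i(\eta)-\deg\eta\Big)\qquad\text{for small }s\geq0 .
\end{equation}

Along a segment, $\log\|\phi_i\|$ is a maximum of affine functions. The function $\on{ht}$ is convex too, because the degrees of two generically opposite filtrations have sum at most $0$. So $f$ is convex. By \eqref{eq-slope} and \ref{strict}, a lattice with semistable special fiber is the unique minimum of $f$. This proves that $\ov Y_{\mathbf a}$ is separated.

\sssec{Proof of (c): existence}
Fix a lattice $b_0$. If a bundle is very unstable, its Harder--Narasimhan filtration violates \eqref{eq-ss} whatever $\phi$ is, and the graded bundle has the same polygon. The other bundles form a bounded family. So do the graded bundles of their destabilizing filtrations of test type. Hence there is a quasi-compact open $\mf B\subset\Bun_G$, containing the special fiber of $b_0$, with the following property: every unstable point with bundle in $\mf B$ has a destabilizing filtration with graded bundle in $\mf B$.

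By \eqref{eq-slope}, it suffices to show that $f$ attains its infimum on the lattices with special fiber in $\mf B$. Here we allow all valued extensions of $K$. Take a minimizing sequence $(b_n)$, and enlarge $K$ so that it is defined over $K$.

Let $Z\to\mf B$ be a smooth affine cover, and let $\mc J$ be the affine $K$-scheme of pairs $(z,\cE_z\simeq\cE)$. Each $b_n$ comes from a point of $\mc J(K)$ with $z\in Z(R)$. Let $\delta(b)$ be the logarithm of the Gauss norm of the identity of $V_0(\cE)$, from $b$ to $b_0$. In a bounded family of bundles, the Gauss norm of a section can be read on a jet of fixed order. So, for a suitable $Z$, each of $\on{ht}$, $\log\|\phi_i\|$ and $\delta$ has the form $\log\max_j|f_j|$ for finitely many regular functions $f_j$ on $\mc J$. The coordinates on $\mc J$ have logarithmic size at most a constant times $1+\delta$.

Pass to a subsequence on which $\delta(b_n)$ is bounded or tends to infinity. Put $\epsilon_n=1$ in the first case and $\epsilon_n=1/\delta(b_n)$ in the second. Consider the sequences $(c_n)$ in $K$ with $|c_n|^{\epsilon_n}$ bounded. The limit of $|c_n|^{\epsilon_n}$ along a non-principal ultrafilter is a seminorm on them, and the quotient by its kernel is a valued field $K'\supset K$. Our points define a point of $\mc J(K')$ with $z$ integral, hence a lattice $b'$ with special fiber in $\mf B$.

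In the first case $K'$ is a valued extension of $K$, and $b'$ attains the infimum. In the second case the valuation of $K'$ is trivial on $K$. The constant lattice $b'_0$ has special fiber $y$, which is semistable. But $b'\neq b'_0$ since $\delta(b')=1$, and
$$f(b')-f(b'_0)=\lim\epsilon_n\big(f(b_n)-f(b_0)\big)\leq0 .$$
This contradicts uniqueness. So the second case does not occur.
\cqfd

\begin{cor}\label{cor-rad}
In the setting of \ref{coeff}, let $\cF$ be the direct image on $Y$ of $\cF_W\otimes L$. For every $c$, the radical $\Rad^j_W(L)$ is contained in the image of the connecting map
$$H^{j-1}_c\big(\ov Y(c)\sm Y,\jmath_*\cF\big)\to H^j_c(Y,\cF).$$
\end{cor}

\dem
A class in the radical comes from $H^j_c(Y_{\mathbf a},\cF)$ for some $\mathbf a$ with $\ov Y_{\mathbf a}\subset\ov Y(c)$. It suffices to show that it dies in $H^j_c(\ov Y_{\mathbf a},\jmath_*\cF)$. The dual of this group is $H^{-j}(\ov Y_{\mathbf a},\jmath_!\mb D\cF)$.

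The stack $\ov Y_{\mathbf a}$ has finite diagonal and a proper coarse space. Direct image to the coarse space commutes with $\jmath_!$ by proper base change. Since $\cF$ comes from $Y_N$, whose stabilizers are $p$-groups, the dual group equals $H^{-j}_c(Y_{\mathbf a},\mb D\cF)$. Our class pairs trivially with it.
\cqfd

\section{A Hecke relation on the boundary}

\subsection{Statement}

\sssec{}
Let $\mathsf L$ be the set of Weyl conjugates of the $\pm\lambda_i$. We view its elements as characters of $\wh T$. For a finite family $\mathsf Z$ of units of $\Lambda$, put
$$R_{\mathsf Z}(g,g')=\prod_{\zeta\in\mathsf Z}\ \prod_{\mu,\mu'\in\mathsf L}\big(\mu(g)-\zeta\,\mu'(g')\big)\qquad(g,g'\in\wh T).$$
This is invariant under $\mathsf W\times\mathsf W$. So it is a class function on $\wh G\times\wh G$, and by the Satake isomorphism it defines a Hecke operator at any pair of places.

Keep the setting of \ref{coeff}, with $L=\bigotimes_{w\in Q}L_w$ and each $L_w$ free over $\Lambda$. A \emph{test datum} $(v,v',w,u,\mathsf Z)$ consists of:
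\begin{itemize}
\item distinct places $v,v'$ outside $N\cup Q$, and a place $w\in Q$;
\item a function $u\in F^\times$ with divisor $v-v'$ and $u\equiv1$ modulo $N+Q-w$;
\item a family $\mathsf Z$ such that $\prod_{\zeta\in\mathsf Z}(\lambda_i(u(w))-\zeta)$ kills $L_w^{U(k_w)}$, for every $P_J=MU$ and every $i\in J$.
\end{itemize}
Its Hecke operator is $R_{\mathsf Z}$ at the places $v,v'$.

\begin{thm}\label{thm-boundary}
There is an integer $a$, depending only on $X$, $G$ and the bound defining $Y$, with the following property. Let $R_0,\dots,R_h$ be the Hecke operators of $h+1$ test data whose sets $\{v,v',w\}$ are disjoint. Then $(R_0\cdots R_h)^a$ kills $\Rad^j_W(L)$.
\end{thm}

\subsection{Level structures at good places}

\sssec{}\label{tower}
Let $\Sigma$ be a finite set of places, with rings $\mc O_\Sigma\subset F_\Sigma$. Let $\ov Y_n\to\ov Y$ classify the trivializations $\varepsilon$ of $\cE$ over $n\Sigma$ in which $\phi=\mf s(t)$. Write $\lambda=(q-1)\lambda'$, and let $A^\circ$ act on $\varepsilon$ through $\lambda'^{-1}$. Over $Y$, the map $\varepsilon\mapsto\varepsilon\lambda'(t)$ identifies $\ov Y_n$ with the cover of level $n\Sigma$.

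The morphism $\ov Y_n\to\ov Y$ is locally a base change of the map
$$(g,t)\mapsto g\,\mf s(t)\,\ta g^{-1}$$
on jets along $n\Sigma$. Let $t$ have type $P$. By (V2), a non-empty fiber is a torsor under an extension of $M(\mc O_{n\Sigma})$ by the Frobenius kernel of the jets of $U$. This group scheme has order $\#P(\mc O_{n\Sigma})$. The source and the jets of $\mb V^0$ are smooth of the same dimension, so the map is flat. By Lang's theorem for $M$, the image of $\ov Y_n$ for $n\geq1$ is the locus of points which are good at $\Sigma$. This locus is therefore open.

Fix $P=P_J$, and let $A_P\subset A$ be the open set where $t_j\neq0$ for $j\notin J$. Over $A_P$ the group $P(F_\Sigma)$ acts on $\varprojlim\ov Y_n$. An element $g$ reglues the bundle by $\lambda'(t)g\lambda'(t)^{-1}$, which is regular in $t\in A_P$. On $Y$ this is the usual action on level structures.

Take the strict henselization of a chart at a good point of type $P$. The finite part of $\ov Y_n$ over it has degree $\#P(\mc O_{n\Sigma})$. So over the open part $Y$ it is a reduction of the level torsor to $P(\mc O_{n\Sigma})$.

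\sssec{}\label{hecke}
Consider a Hecke correspondence on $Y$ at $\Sigma$. Take its closure in the stack of pairs of degenerate shtukas with the same $t$ and a bounded modification at $\Sigma$ between them. The closure is proper over both copies of $\ov Y$, because a lattice is determined at the generic point of the special fiber. Corresponding points have the same $\phi$ generically on $X$. So type and transversality are preserved, and depth changes by a bounded amount.

Goodness at any place is also preserved. This is clear outside $\Sigma$. At a place of $\Sigma$ it follows from \ref{tower} and the Iwasawa decomposition, since near a good point every modification is given by an element of $P$.

The Hecke correspondences extend by adjunction to $\jmath_*\cF$. Let $Z$ be a locally closed set of transversal points outside $Y$, defined by conditions on the type and on goodness. Put $Z(c)=Z\cap\ov Y(c)$. The groups $H^j_c(Z(c),\jmath_*\cF)$ form a projective system as $c\to\infty$. The Hecke algebras act on it as a pro-object. The action is compatible with excision and with the connecting map of Corollary \ref{cor-rad}.

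\sssec{}\label{functorB}
From now on $\cF$ denotes the sheaf $\cF_W\otimes L'$ on $Y$. Here $L'$ is a $\Lambda$-free representation of $G(\mc O_{N'})$, and $N'$ is a divisor disjoint from $\Sigma$. We assume that $Z$ consists of points of type $P$ which are good at $\Sigma$. Let $Z_n\subset\ov Y_n$ be its preimage. Up to a universal homeomorphism, $Z_n$ is an $M(\mc O_{n\Sigma})$-torsor over $Z$.

Let $L''$ be a finite $\Lambda[P(\mc O_{n\Sigma})]$-module. By \ref{tower} it defines a local system on punctured henselian neighborhoods of $Z$. So we have a complex
$$\Psi(L'')=\jmath_*(\cF\otimes L'')|_Z .$$
Globally, it is obtained from $(\jmath_*\cF)|_{Z_n}\otimes L''$ by taking the direct image to $Z$ and then derived $P(\mc O_{n\Sigma})$-invariants. Let $\mathsf B(L'')$ be the pro-object $\big(H^j_c(Z(c),\Psi(L''))\big)_c$.

For $H=G,P,M$, let $\mc C_H$ be the following category. Its objects are the finite smooth $\Lambda[H(\mc O_\Sigma)]$-modules. Its morphisms are the $H(F_\Sigma)$-maps between their compact inductions. Restriction and $U(F_\Sigma)$-coinvariants give functors
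$$\mc C_G\to\mc C_P\to\mc C_M .$$
On spherical Hecke algebras the composite is the unnormalized Satake transform.

The Hecke correspondences for the action of $P(F_\Sigma)$ in \ref{tower} make $\mathsf B$ a functor on $\mc C_P$. Its restriction to $\mc C_G$ gives the action of \ref{hecke}, because near $Z$ the $G(F_\Sigma)$-tower is induced from the $P(F_\Sigma)$-tower.

\subsection{The complex $\jmath_*\cF$ near deep points}

The stack $\ov Y$ is singular, and $\cF$ may be wildly ramified along the boundary. We compare $\jmath_*\cF$ with a complex which has more symmetries.

\sssec{}\label{reglue}
Define $\cA$ as we defined $\ov Y$, with the following change. The source of $\phi$ is an arbitrary bundle $\cE_1$, given with an isomorphism $\iota:\cE_1|_{N'}\simeq\ta\cE|_{N'}$. The sheaf $\cF$ depends only on the data at $x$ and $N'$. So it is defined on the locus $t\in A^\circ$ of $\cA$. Let $\cG=\jmath_*\cF$ on $\cA$. There is an obvious morphism $\ov Y\to\cA$.

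Let $S$ be a smooth scheme and $\Delta\subset X\times S$ a relative effective divisor disjoint from $x$ and $N'$. A \emph{trivialization of $\phi$} along $\Delta$ is a pair of trivializations of $\cE'$ and $\cE_1$, on the formal completion, in which $\phi=\mf s(t)$. By (V2), these form a pro-smooth stack over $S\times\cA$.

Take a section of $\wt G$ on the punctured completion, defined over $S\times A_P$. Regluing by it is an automorphism of this stack, which preserves $t$ and $\cF$. By smooth base change, \emph{it preserves the pullback of $\cG$}. We use this in two cases.

(i) For $g\in U^-$, the section $(\lambda(t)^{-1}g\lambda(t),g)$. At points of type $P$ it changes only $\cE_1$.

(ii) For $g$ in the center of $M$, the section $(g,g)$. Here it is enough to have a trivialization up to $M$, and the construction is equivariant for $A^\circ$.

\begin{lem}\label{lem-slice}
For each $n$ there is a $c$ such that the base change map $\cG|_{\ov Y_n}\to\jmath_*\cF$ is an isomorphism over $\ov Y(c)$.
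\end{lem}

\dem
Let $\cA_n\to\cA$ be the smooth morphism classifying trivializations $(\varepsilon,\varepsilon_1)$ of $\phi$ over $n\Sigma$. Extend $\iota$ to $N''=N'+n\Sigma$ by $\varepsilon_1\mapsto\ta\varepsilon$. Then $\ov Y_n$ classifies points of $\cA_n$ together with an extension of $\iota$ from $N''$ to $X$. We work on the $A^\circ$-torsors over these stacks. Choose $c$ so that \eqref{eq-H1} holds.

Let $R$ be the completed local ring of a smooth chart of $\ov Y_n$ at a closed $c$-deep point. Choose a general $y\in X(k)$, and trivialize $\phi$ over $R$ along $y$. The second projection of $\wt G_t$ is $P^-$. By \eqref{eq-H1}, loops at $y$ in $\mf p^-$ span $H^1(X,\mf g_{\cE_1}(-N''))$. As $\wt G$ is smooth, there is a formal family $g(t,s)$ of loops in $\wt G$, with $s=(s_1,\dots,s_m)$ and $g(t,0)=1$, whose derivatives in $s$ span this space. Regluing by it gives a morphism
$$\on{Spec}R[[s]]\to\cA_n .$$
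The pullbacks of $t$ and $\cF$ come from $R$.

We claim that this morphism is formally smooth. Let $C'\to C$ be a small extension of Artin local $k$-algebras, with kernel $\mc I$. Suppose that a point of $\cA_n(C')$ is given, with a lift of its reduction to a map $R[[s]]\to C$. Lift $s$ and the trivialization at $y$ to $C'$, and undo the regluing. The result is a $C'$-point of $\cA_n$ whose reduction lies in $\ov Y_n$.

The obstruction to lifting $\cE_1\simeq\ta\cE$ compatibly with $\iota$ lies in $H^1(X,\mf g_{\cE_1}(-N''))\otimes\mc I$. Changing $s$ by elements of $\mc I$ changes $\cE_1$ by an arbitrary class in this group. It does not change $\ta\cE$, since Frobenius kills $\mc I$. So we can remove the obstruction, and then lift to the chart. The two trivializations at $y$ which we now have agree modulo $\mc I$. Their difference commutes with $g(t,s)$, which is trivial modulo the maximal ideal. So they give the same regluing. This proves the claim.

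The morphism is therefore regular, and so is $R\to R[[s]]$. By Popescu's theorem $\jmath_*$ commutes with regular base change. Both stalks in question are thus identified with the cohomology of $\cF$ on the locus $t\in A^\circ$ of $\on{Spec}R[[s]]$.
\cqfd

\begin{cor}\label{cor-M}
For $c$ large we have $\Psi(L'')=\cG\otimes(L'')^{U(\mc O_\Sigma)}$ on $Z(c)$. The functor $\mathsf B$ factors through $\mc C_M$.
\end{cor}

\dem
The first claim follows from Lemma \ref{lem-slice}, since $U(\mc O_\Sigma)$ is a pro-$p$ group acting trivially on the reduction of $Z_n$. So $\mathsf B$ inverts every map of $P(\mc O_\Sigma)$-modules which is bijective on $U(\mc O_\Sigma)$-coinvariants.

Let $L''$ be a module over $M(\mc O_\Sigma)$. Let $z$ be a central element of $M(F_\Sigma)$ which strictly contracts $U$. The compact induction of $L''$ to $P(F_\Sigma)$ has the endomorphism $[g,l]\mapsto[gz^{-1},l]$. Up to an isomorphism, it is induced by
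$$\Ind_{zP(\mc O_\Sigma)z^{-1}}^{P(\mc O_\Sigma)}L''\to L'' ,$$
so $\mathsf B$ inverts it. The inductive limit along this endomorphism is the compact induction of $L''$ to $M(F_\Sigma)$. Hence morphisms in $\mc C_M$ are obtained from morphisms in $\mc C_P$ by inverting maps which $\mathsf B$ inverts.
\cqfd

\sssec{}\label{descent}
Let $\cA_P\to\cA$ classify points of type $P$, with their reductions of $\cE'$ to $P$ and of $\cE_1$ to $P^-$. We restrict to the open part where the twist of $U^-$ is negative, as in \ref{deep}. Let $\cA_P\to\mc M$ be the map which remembers, of the $P^-$-bundle, only its $M$-bundle and its restriction to $N'$. All other data are kept, including $\phi_M$ and $\iota$.

This map is smooth. A fiber classifies torsors under the twist of $U^-$ which are trivialized on $N'$. Filter this group by line bundles, and represent a basis of each $H^1$ by polar parts at one general point of $X$. We see that the fiber is an affine space, parametrized by regluing as in \ref{reglue}(i). So $\cG$ is constant on the fibers. Therefore \emph{$\cG|_{\cA_P}$ is the pullback of a complex on $\mc M$}.

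\subsection{The center of the Levi subgroup}

\begin{prop}\label{prop-center}
Let $u\in F^\times$ be a non-constant unit outside $\Sigma$ with $u\equiv1$ modulo $N'$. Let $i\in J$, and put $z=\lambda_i(u)\in M(F_\Sigma)$. Then $z-1$ is nilpotent on $\mathsf B(L'')$, of order $O(1)$.
\end{prop}

\dem
We use the description of Corollary \ref{cor-M}. The element $z$ acts through its action on $\varprojlim Z_n$ and the isomorphism of \ref{reglue}(ii). The modulus character does not intervene, by the product formula.

This action preserves the divisors $D_j$ and $D'_j$. Fixing their degrees cuts $Z$ into $O(1)$ locally closed pieces. Each piece maps to a product of symmetric powers of $X$, of dimension $O(1)$. By base change and the Leray spectral sequence, it suffices to prove that $z$ acts as the identity on the cohomology of each geometric fiber $Z_D$, with a loss in $c$ independent of $D$. We construct a homotopy.

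Put $u_s=1+s(u-1)$. Let $S\subset\mb A^1$ be the open set where the zeros of $u_s$ avoid $x$, the divisors $D_j$ and $D_j'$, and their pullbacks by $\tau$. It contains $0$ and $1$, because $Z$ is good at $\Sigma$. Let $\Delta$ be the sum of the polar divisor of $u$ and the zero divisor of $u_s$. Along $\Delta$, the reductions to $P$ and $P^-$ are opposite on $\cE$ and on $\ta\cE$, and $\phi$ lies in $\mb V^0$. So $\phi$ has there a canonical trivialization up to $M$. Regluing by $\lambda_i(u_s)$ gives
$$\mf r:S\times Z_D\to\cA_P ,\qquad\mf r^*\cG\simeq\on{pr}_2^*\cG .$$

The map $\mf r$ does not land in $\ov Y$, because $\ta u_s\neq u_s$. We correct it as follows. Keep the reglued bundles $\cE$ and $\cE'$ with their reductions. Multiplication by $\lambda_i(u_s)$ identifies their three $M$-bundles with the old ones. Transport $\phi_M$ by these identifications. By \ref{points} this defines a degenerate shtuka with the same divisors. We obtain a family of automorphisms
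$$\mf a:S\times Z_D\to Z_D .$$
It changes the depth by an amount bounded in terms of $u$. It lifts to $\varprojlim Z_n$, since this torsor depends only on the $M$-bundles and the generic isomorphisms between them. For $s=0$ the lift is the identity, and for $s=1$ it is the action of $z$.

The source $M$-bundles of $\mf a$ and $\mf r$ are identified by $\lambda_i(\ta u_s/u_s)$, which is the identity on $N'$. So $\mf a$ and $\mf r$ have the same image in $\mc M$. By \ref{descent} we get $\mf a^*\cG\simeq\on{pr}_2^*\cG$. For $s=0$ and $s=1$ we have $\mf a=\mf r$, and this is the regluing isomorphism.

Thus $\mf a$ induces a morphism between two constant sheaves on $S$, namely the cohomology groups of $Z_D(c')$ and $Z_D(c)$ for $c'-c$ large. As $S$ is connected, its fibers at $0$ and $1$ agree.
\cqfd

\noindent{\bf Proof of Theorem \ref{thm-boundary}.}
Let $\Sigma_0,\dots,\Sigma_h$ be the sets of places of the test data. Every transversal point is good at one of them. Partition the transversal boundary according to the type $P_J$ and the first good $\Sigma_m$. There are at most $2^r(h+1)$ pieces. By Corollary \ref{cor-rad} and \ref{hecke}, it suffices to show that a bounded power of $R_m$ kills the pro-object attached to such a piece.

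Apply the above with $\Sigma=\Sigma_m=\{v,v',w\}$, $N'=N+Q-w$ and $L''=L_w$. Choose $i\in J$. By Corollary \ref{cor-M}, the Hecke algebras at $v$ and $v'$ act through those of $M$. In $\mc C_M$, the element $\lambda_i(u)$ is a product of three factors: the central Hecke operator at $v$ attached to $\lambda_i$, the inverse of that at $v'$, and $\lambda_i(u(w))$. The normalizing factors at $v$ and $v'$ cancel, since $\deg v=\deg v'$. By Proposition \ref{prop-center} and the condition on $\mathsf Z$, the operator
$$\prod_{\zeta\in\mathsf Z}\big(\mu(g)-\zeta\,\mu(g')\big)$$
is nilpotent of bounded order, where $\mu$ is $\lambda_i$ or $-\lambda_i$ according to conventions. It divides $R_m$ in the Hecke algebra of $M$.
\cqfd

\section{Poincar\'e duality at irreducible parameters}

We fix an irreducible $\sigma$, and $e$ as in \ref{def-e}. Put $\Lambda_0=\mb F$ if $\Omega=\ov{\mb F}$, and $\Lambda_0=\Oe$ if $\Omega=\ov E$. In this section we prove:

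\begin{thm}\label{thm-rad}
If $W$ is free over $\Lambda_0$, then $(\Rad^j_W)_\sigma=0$ for all $j$.
\end{thm}

We work modulo $\varpi^s$, with $s=1$ if $\Lambda_0=\mb F$. In the other case all bounds have to be independent of $s$.

\subsection{A lemma on depth}

\begin{lem}\label{lem-depth}
Let $m\geq2d+2$, $b\geq1$, $n_1>2^mb$, and
$$\Lambda=\Oe_s[z_1,\dots,z_m]/(z_1^{n_1},\dots,z_m^{n_1}).$$
Let $C\in D(\Lambda)$ be such that $C\otimes^L_\Lambda\Pi$ lies in degrees $[-d-1,d]$ for every finite module $\Pi$. Let $e_1$ be an endomorphism of $C$ such that every $e_1z_j^b$ kills $H^*(C)$. Then $H^*(C\otimes^L_\Lambda\Oe_s)$ is killed by a power of $e_1$ depending only on $d$, $m$ and $n_1$.
\end{lem}

\dem
Put $b_j=2^{j-1}b$. Let $K_j$ be the Koszul complex of $z_1^{b_1},\dots,z_j^{b_j}$, placed in degrees $[0,j]$. The cohomology of $C\otimes K_{j-1}$ is killed by $(e_1z_j^b)^{2^{j-1}}$. So every class in it lifts to $C\otimes K_j$ after multiplication by $e_1^{2^{j-1}}$. Hence $e_1^{2^m}H^i(C)$ lifts to $H^i(C\otimes K_m)$.

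The map $K_m\to\Lambda\to\Oe_s$ factors through the tensor product over $\Oe_s$ of the complexes
$$\Oe_s[z_j]/z_j^{n_1-b_j}\xrightarrow{\ z_j^{b_j}\ }\Oe_s[z_j]/z_j^{n_1}.$$
This product is quasi-isomorphic to $\Pi[-m]$ for a finite module $\Pi$. For $i\leq d$ we have $H^{i-m}(C\otimes^L\Pi)=0$. So $e_1^{2^m}$ kills the image of $H^i(C)$ in $H^i(C\otimes^L\Oe_s)$.

The cokernel embeds in $H^{i+1}(C\otimes^L\mc I)$, where the augmentation ideal $\mc I$ is an iterated extension of fewer than $n_1^m$ copies of $\Oe_s$. We conclude by descending induction on $i$.
\cqfd

\subsection{Auxiliary levels}

\sssec{}\label{aux}
For every standard Levi subgroup $M$, choose a character $\chi_M$ of $M$ which pairs non-trivially with each $\mu\in\mathsf L$ central in $M$. Let $n_0$ bound the absolute values of these pairings. For a unit $\zeta$, let $\mathsf Z(\zeta)$ be the family of the $\zeta^i$ with $0<|i|\leq n_0$.

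Let $m=2d+2$, and let $\Lambda$ be as in Lemma \ref{lem-depth}, with $n_1$ to be chosen later. Take a power $\ell^t$ which is zero in $\Oe_s$ and satisfies $(1+z_j)^{\ell^t}=1$. Choose disjoint sets $Q_1,\dots,Q_m$, each of $h+1$ places outside $N$, with $\#k_w\equiv1$ modulo $\ell^t$. Let $Q$ be their union. For $w\in Q_j$, let $\delta_w$ generate the $\ell$-Sylow subgroup of $k_w^\times$. Choose a character $\psi_w:k_w^\times\to\Lambda^\times$ with $\psi_w(\delta_w)=1+z_j$.

For each $w$, take a standard parabolic subgroup $P_w$ with Levi subgroup $M_w$. Take also an $\Oe_s$-free cuspidal representation $\pi_w$ of $M_w(k_w)$ on which the central elements of $\ell$-power order act trivially. Put
$$L_w=\Ind_{P_w(k_w)}^{G(k_w)}\big(\pi_w\otimes(\psi_w\circ\chi_{M_w})\big),\qquad L=\bigotimes_{w\in Q}L_w .$$

Let $P_J=MU$ and $i\in J$. The module $L_w^{U(k_w)}$ is a direct sum over double cosets. By cuspidality, only those $y\in\mathsf W$ with $M_w\subset y^{-1}My$ contribute. On such a summand $\lambda_i(\delta_w)$ acts by $(1+z_j)^{\langle\chi_{M_w},y^{-1}\lambda_i\rangle}$. So if $u(w)=\delta_w^{\pm l}$, we may use $\mathsf Z((1+z_j)^l)$ in a test datum.

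\begin{lem}\label{lem-galois}
There are an integer $b$ and a polynomial $g\in\Lambda_0[z]$ with $g(0)\neq0$, such that $e^bg(z_j)z_j^b$ kills $\Rad^*_{W/\varpi^s}(L)$ for every $j$. They do not depend on $s$, $n_1$, $Q$ or the $\pi_w$.
\end{lem}

\dem
Let $\Phi$ be the free group on symbols $\gamma_1,\dots,\gamma_n,\varphi,g_0,\dots,g_h$. The ring
$$\mc R=\Lambda_0[\Hom(\Phi,\wh G)]^{\wh G}[\zeta^{\pm1}]$$
is noetherian, and its geometric points come from homomorphisms \cite{Ses}. Let $\mf b\subset\mc R$ be the ideal generated by the elements
\begin{equation}\label{eq-gen}
\prod_{i=0}^hR_{\mathsf Z(\zeta^{l_i})}\big(g_i^{l_i}c_i\varphi,\ \varphi\big)^{a+2d+1},\qquad l_i\in\mb Z,\quad c_i\in[\Phi,\Phi].
\end{equation}
It is generated by finitely many of them, and it is independent of the choices in \ref{aux}.

\emph{At a geometric zero of $\mf b$ where $e\neq0$, $\zeta$ is a root of unity.} Such a point comes from an irreducible homomorphism $\sigma'$ on $\Phi$. The pairs $(l_i,c_i)$ vary independently, so for some $i$ the $i$-th factor of \eqref{eq-gen} vanishes for all $(l_i,c_i)$. Let $H$ be the Zariski closure of the image of $\sigma'$. By \ref{conv-irr}, $[H,H]$ has finite index in $H$. If $l$ is a multiple of this index, then $\sigma'(g_i^l[\Phi,\Phi])$ is dense in $[H,H]$, which contains $1$. Hence
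$$R_{\mathsf Z(\zeta^l)}\big(\sigma'(\varphi),\sigma'(\varphi)\big)=0$$
for infinitely many $l$. So $\zeta^{l'}$ lies in a fixed finite set for infinitely many integers $l'$, and the claim follows.

Apply this to the finitely many minimal primes of $\mf b$. We find $l>0$ such that a power of $e(\zeta^l-1)$ lies in $\mf b$. Put $\zeta=1+z$. Then $e^bg(z)z^b\in\mf b$ for suitable $b$ and $g$ with $g(0)\neq0$.

It remains to specialize. Write $Q_j=\{w_0,\dots,w_h\}$. Send $\zeta$ to $1+z_j$, and the $\gamma_i$ to the elements of \ref{def-e}. Send $g_i$ to an element of the inertia group at $w_i$ which corresponds to $\delta_{w_i}$ by class field theory.

Our finitely many generators involve finitely many functions $\gamma\mapsto\on{tr}_V(\gamma)$, with values in the endomorphisms of $H^*_{W/\varpi^s}(L)$. By \ref{coeff} these factor through a quotient $\ov\Gamma$ of $\Gamma$ whose degree $0$ part is finite. We may assume that $\ov\Gamma$ maps onto the ray class group of conductor $N+Q$.

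Send $\varphi$ to an element of very large degree. Fix one generator. By Chebotarev's theorem there are distinct places $v_i,v'_i$ outside $N\cup Q$, whose Frobenius classes in $\ov\Gamma$ are those of $g_i^{l_i}c_i\varphi$ and $\varphi$. Then $v_i-v_i'$ is the divisor of a function $u_i$, with $u_i\equiv1$ modulo $N+Q-w_i$ and $u_i(w_i)=\delta_{w_i}^{\pm l_i}$. These are test data. By Theorem \ref{thm-boundary} and the comparison of Hecke and excursion operators in \ref{coeff}, the generator kills the radical. Hence so does $\mf b$.
\cqfd

\subsection{Proof of Theorem \ref{thm-rad}}

\sssec{}\label{cone}
Let $C_Q$ be the cone of the map from compactly supported to ordinary cohomology, at level $N+Q$ and with coefficients $\cF_{W/\varpi^s}$. It is a complex of $\Oe_s[G_Q]$-modules. By \ref{facts}(d), the operator $e$ and the transpose of $e\circ\theta$ form a commutative square in the derived category. We extend them to an endomorphism $e$ of $C_Q$.

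For any finite module $L$, the complex $C(L)=C_Q\otimes^L_{\Oe_s[G_Q]}L$ is the corresponding cone for $\cF_{W/\varpi^s}\otimes L$ on $Y_N$. This holds because both cohomology theories have bounded amplitude. So $C(L)$ lies in degrees $[-d-1,d]$.

Take $L$ as in \ref{aux}. The cohomology of $C(L)$ is an extension of the radical by the cokernel of the map to ordinary cohomology. Lemma \ref{lem-galois} controls the radical.

To control the cokernel, give ordinary cohomology its profinite topology as a dual. Its quotient by the closure of the image is dual to the radical for $(W^\vee,L^\vee)$. Lemma \ref{lem-galois} applies to these data with $e\circ\theta$ and $\chi_M^{-1}$, since its proof uses only that $e$ vanishes on reducible tuples. By Lemma \ref{lem-finite}, $e^{2d+1}$ is continuous with finite image on ordinary cohomology. So it maps the closure of the image into the image itself.

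After enlarging $b$ and $g$, we conclude that $e^bg(z_j)z_j^b$ kills $H^*(C(L))$. Now fix $n_1>2^mb$. In $\Lambda$ the element $g(z_j)$ divides $g(0)^{n_1}$. So Lemma \ref{lem-depth} applies with $e_1=g(0)^{n_1}e^b$. We find that
\begin{equation}\label{eq-killed}
e_1^{a_1}\ \text{ kills }\ H^*\Big(C\Big(\bigotimes_{w\in Q}\Ind_{P_w(k_w)}^{G(k_w)}\pi_w\Big)\Big),
\end{equation}
where $e_1$ and $a_1$ do not depend on $s$, $Q$ or the $\pi_w$.

\sssec{The case $\Omega=\ov{\mb F}$}
Here $s=1$ and $g(0)$ is a unit. We may enlarge $\mb F$ so that it splits all Levi subgroups of $G_Q$. We claim that the telescope $C_Q[e^{-1}]$ is zero.

If not, choose a minimal parabolic subgroup $\prod P_w(k_w)$ for which the Jacquet module of $C_Q[e^{-1}]$ is nonzero. By minimality, the cohomology of this Jacquet module is cuspidal. Its top cohomology has a simple quotient, which we write as $\bigotimes\pi_w^\vee$. Central elements of $\ell$-power order act trivially on a simple module. The derived tensor product of the Jacquet module with $\bigotimes\pi_w$ is nonzero in top degree. This contradicts \eqref{eq-killed}.

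Taking $L$ trivial, we see that $e$ is locally nilpotent on $\Rad^j_W$.

\sssec{The case $\Omega=\ov E$}
Take $P_w=B$ and $\pi_w$ trivial. The composite $\Oe_s\to\Ind_{B(k_w)}^{G(k_w)}\Oe_s\to\Oe_s$ is multiplication by $\#(G/B)(k_w)$, which equals $\#\mathsf W$ in $\Oe_s$. So by \eqref{eq-killed}, the operator
$$e_2=(\#\mathsf W)^{m(h+1)}e_1^{a_1}$$
kills $\Rad^j_{W/\varpi^s}$ for every $s$.

Let $\varpi^{t_0}$ kill the torsion of $H^*_{W^\vee}$. Then $\varpi^{t_0}H^{-j}_{W^\vee/\varpi^s}$ lifts to $H^{-j}_{W^\vee}$. So the reduction of $\varpi^{t_0}\Rad^j_W$ lies in $\Rad^j_{W/\varpi^s}$. Hence $e_2\varpi^{t_0}\Rad^j_W\subset\varpi^sH^j_W$ for all $s$. By Lemma \ref{lem-finite},
$$e\,e_2\,\varpi^{t_0}\Rad^j_W\subset\bigcap_s\varpi^sH^{j,\cusp}_W=0 .$$
The operator on the left does not vanish at $\sigma$.
\cqfd

\section{Vanishing outside the middle degree}

In \ref{sub-K} and \ref{sub-Artin} the coefficient field $\Lambda$ is $\mb F$ or $E$. Put $n=\dim G/B$. Fix a dominant coweight $\lambda$, and put $\mu=\lambda+2\rho^\vee$ and $d_\mu=\langle2\rho,\mu\rangle$.

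\subsection{A complex on the affine grassmannian}\label{sub-K}

\sssec{}\label{sections}
Let $j_\mu:\Gr^\mu\to\Gr^{\leq\mu}$ be the open orbit in the Schubert variety. Let $\mc O(1)$ be the ample determinant line bundle attached to $V_0$. The first congruence subgroup of $G[[t]]$ is pro-unipotent. So for some $l>0$ it fixes a nonzero section of $\mc O(l)$ which vanishes outside $\Gr^\mu$.

The space of all such sections is stable under $G[[t]]$, so it has no common zero on $\Gr^\mu$. The orbits of the congruence subgroup on $\Gr^\mu$ are the fibers of the projection to $G/B$. Hence we can choose $n+1$ such sections $s_0,\dots,s_n$ with no common zero on $\Gr^\mu$.

Let $\on{pr}$ be the $G$-torsor over $[G[[t]]\backslash\Gr^\mu]$ given by $G[[t]]\to G$. Put
$$\mc K=j_{\mu*}\on{pr}_*\Lambda\,[d_\mu+n+\dim G].$$

\begin{lem}\label{lem-K}
The complex $\mc K$ lies in perverse degrees $\leq0$, and $\on{IC}_\lambda$ is a constituent of ${}^pH^0(\mc K)$.
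\end{lem}

\dem
The cohomology sheaves of $\on{pr}_*\Lambda$ are constant. The top one has rank one and degree $\dim G$. By \ref{sections}, $\Gr^\mu$ is a union of $n+1$ affine open sets, so $j_{\mu*}\Lambda[d_\mu]$ lies in perverse degrees $\leq n$. By duality, $j_{\mu!}\Lambda[d_\mu]$ lies in degrees $\geq-n$, and we must find $\on{IC}_\lambda$ in its perverse cohomology of degree $-n$.

Let $\Lambda=E$. Let $S_\nu$ be a semi-infinite orbit and put $D=\langle\rho,\mu+\nu\rangle$. By \cite{MV}, the weight space $\nu$ of ${}^pH^i(j_{\mu!}E[d_\mu])$ is $H^{2D+i}_c(S_\nu\cap\Gr^\mu)$, and this variety has dimension $D$. Macdonald's formula \cite{Mac} reads
$$\sum_\nu q^{-\langle\rho,\mu+\nu\rangle}\,\#(S_\nu\cap\Gr^\mu)(\Fq)\,[\nu]=\sum_{\mathsf A}(-q^{-1})^{\#\mathsf A}\on{ch}\Big(\mu-\sum_{\beta\in\mathsf A}\beta\Big).$$
Here $\mathsf A$ runs over the sets of positive coroots, and $\on{ch}$ is the Weyl character. The formula holds for all powers of $q$. The coefficient of $q^{-n}$ is $(-1)^n\on{ch}(\lambda)$.

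The eigenvalues of Frobenius on $H_c^{2D+i}$ are algebraic integers divisible by $q^{D+i}$ \cite{Del}. So the eigenvalue $q^{D-n}$ occurs only for $i\leq-n$, hence only for $i=-n$. These generalized eigenspaces form a subrepresentation of ${}^pH^{-n}$ with character $\on{ch}(\lambda)$.

For $\Lambda=\mb F$, the reduction of ${}^pH^{-n}(j_{\mu!}\Oe[d_\mu])$ modulo $\varpi$ embeds in ${}^pH^{-n}(j_{\mu!}\mb F[d_\mu])$. By the case of $E$, it has the simple module of highest weight $\lambda$ as a constituent.
\cqfd

\subsection{Artin vanishing}\label{sub-Artin}

Take $Y$ bounded by $\mu$. We view $\ta\cE$ as a modification of $\cE$, so that $G[[t]]$ acts on the trivializations of $\cE$. We pull $\mc K$ back to $Y_N$ along the smooth local model map.

\begin{prop}\label{prop-Artin}
For every quasi-compact open $Y'\subset Y_N$ and every $j>0$, the map $H^j_c(Y',\mc K)\to H^j(Y',\mc K)$ is zero.
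\end{prop}

\dem
We may replace $N$ by a large multiple, since the corresponding cover has degree a power of $p$.

\emph{Positivity.} Let $\mc D=\det R\Gamma(X,V_0(\cE))^{-1}$. Fix a large divisor $D$ away from $N$, and put $\mc H=H^0(X,V_0(\cE)(D))$. Then $\mc D\simeq\det\mc H^{-1}$. For $N$ large, restriction to $N$ makes $\mc H$ a subbundle of a trivial bundle, and this subbundle determines $V_0(\cE)$ with its level structure. The morphisms $Y\to\Bun_G\to\Bun_{GL(V_0)}$ are affine. Hence $Y'$ is a quasi-projective scheme and $\mc D$ is ample.

The bundle $\mc H\otimes\mc D$ is an exterior power of $\mc H^\vee$, so it is generated by global sections. Therefore so is $V_0(\cE)_y\otimes\mc D$ for every $y\in X(k)$. Since $\ta\cE\simeq\cE$ away from $x$, the fiber of $\cE$ at the $i$-th Frobenius translate of $x$ is $(\Frob^i)^*\cE_x$. These translates differ from $x$ for $i>0$, because $x$ is generic. Thus
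\begin{equation}\label{eq-gg}
(\Frob^i)^*V_0(\cE)_x\otimes\mc D\ \text{ is generated by global sections for all }i\geq0 .
\end{equation}

\emph{Functions.} Let $\mc T$ be the torsor of frames of $\cE_x$ over the open Schubert stratum of $Y'$, and let $\pi:\mc T\to Y'$ be the projection. Then $\mc K=\pi_*\Lambda[\dim\mc T+n]$. The pullback of $\mc O(1)$ is $\Frob^*\mc D\otimes\mc D^{-1}=\mc D^{q-1}$. So each $s_m$ is a section of $\mc D^{l'}$, with $l'=l(q-1)$, on the torsor of frames over all of $Y'$. The open sets $\mc T_m=\{s_m\neq0\}$, for $0\leq m\leq n$, are quasi-affine and cover $\mc T$.

We claim that there are quasi-finite maps $f_m:\mc T_m\to\mb A^{r_m}$ such that $(\pi,f_m)$ is proper. Choose finitely many generating sections in \eqref{eq-gg}. Their coordinates in the frame are sections $\xi$ of $\mc D$ on $\mc T$. Take the functions $\xi^{l'}/s_m$, and add enough functions to get a quasi-finite map.

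Consider a point of $\mc T_m$ over a valued field, whose image in $Y'\times\mb A^{r_m}$ is integral. Let $g\in G\subset SL(V_0)$ express an integral frame in the given frame, so that $\|g\|\geq1$. Then $\max|\xi|=\|g\|^{q^i}$. Also $|s_m|\leq\|g\|^{l''}$, for an integer $l''$ independent of $i$. So
$$\|g\|^{q^il'}\leq|s_m|\leq\|g\|^{l''}.$$
If $q^il'>l''$, then $g$ is integral and $s_m$ is a unit. This proves the claim.

\emph{Factorization.} Choose a projective compactification $Y'\subset Y''$. For a non-empty subset $\mathsf J\subset\{0,\dots,n\}$, let $\mc T_{\mathsf J}$ be the intersection of the $\mc T_m$ with $m\in\mathsf J$. Let $f_{\mathsf J}:\mc T_{\mathsf J}\to\mb A_{\mathsf J}$ be the product of the $f_m$. The map $(\pi,f_{\mathsf J})$ is finite. Let $\mc S_{\mathsf J}$ be the extension by zero of $(\pi,f_{\mathsf J})_*\Lambda$ to $Y''\times\mb A_{\mathsf J}$.

The direct images of the $\mc S_{\mathsf J}$ on $Y''$ form a \v Cech diagram. Its total complex $\mc S$ restricts to $\pi_*\Lambda$ on $Y'$. So we have a factorization
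$$R\Gamma_c(Y',\pi_*\Lambda)\to R\Gamma(Y'',\mc S)\to R\Gamma(Y',\pi_*\Lambda).$$
The cohomology of $\mc S_{\mathsf J}$ is that of the sheaf $f_{\mathsf J!}\Lambda$ on an affine space. By Artin's theorem it vanishes in degrees $>\dim\mc T$. So the middle term vanishes in degrees $>\dim\mc T+n$.
\cqfd

\subsection{Proof of the main theorems}

\begin{prop}\label{prop-vanish}
For $W$ as in Lemma \ref{lem-exact} and $j\neq0$, we have $H^j_{W,\sigma}=0$.
\end{prop}

\dem
Suppose that one of the functors $W\mapsto H^j_{W,\sigma}$ with $j>0$ is nonzero. By Lemma \ref{lem-exact} there is a largest such $j$, and the functor is nonzero on a simple module. Let $\lambda$ be its highest weight, and form $\mc K$. Let $W_i$ be the representation corresponding to ${}^pH^i(\mc K)$. By exactness and Lemma \ref{lem-K}, we have $H^j_{W_0,\sigma}\neq0$.

Consider the spectral sequence
$$E_2^{i',i}=H^{i'}_{W_i}\ \Longrightarrow\ H^{i'+i}_c(Y_N,\mc K),\qquad i\leq0 .$$
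Its differentials commute with the excursion operators. Indeed, the same spectral sequence exists with extra legs carrying Satake sheaves. It is compatible with functoriality, fusion, specialization, Galois action and partial Frobenius in these legs.

The differentials leaving $E^{j,0}$ land in subquotients of groups $H^{i'}_{W_i}$ with $i'>j$. These vanish at $\sigma$. So the image of $H^j_c(Y_N,\mc K)$ in $H^j_{W_0}$ has localization $H^j_{W_0,\sigma}$. By Proposition \ref{prop-Artin} this image lies in $\Rad^j_{W_0}$. This contradicts Theorem \ref{thm-rad}.

Now let $j<0$. We have just shown that $H^{-j}_{W^\vee,\theta\circ\sigma}=0$. By Lemma \ref{lem-finite}, there is an excursion operator $f$, nonzero at $\sigma$, whose transpose kills $H^{-j}_{W^\vee}$. Then $fH^j_W\subset\Rad^j_W$, and Theorem \ref{thm-rad} gives $H^j_{W,\sigma}=0$.
\cqfd

\sssec{Proof of Theorems \ref{thm-A} and \ref{thm-B}}\label{proof-AB}
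With field coefficients the vanishing is Proposition \ref{prop-vanish}. By \ref{facts}(d) and Lemma \ref{lem-finite}, a class in $H^0_{W,\sigma}$ which is orthogonal to $H^0_{W^\vee,\theta\circ\sigma}$ is orthogonal to all of $H^0_{W^\vee}$. So it is zero by Theorem \ref{thm-rad}. The same holds with the two sides exchanged, and both have finite dimension. Hence the pairing is perfect.

This proves Theorem \ref{thm-B} for $N\neq\emptyset$. The case $N=\emptyset$ follows by taking $G(\mc O_N)$-invariants at a non-empty level.

Let $\Omega=\ov{\mb F}$ and let $W$ be free over $\Oe$. The modules $H^j_{W,\sigma}$ are finitely generated over $\Oe$, and we have exact sequences
$$0\to H^j_{W,\sigma}/\varpi\to H^j_{W/\varpi,\sigma}\to H^{j+1}_{W,\sigma}[\varpi]\to0 .$$
Nakayama's lemma gives the vanishing for $j\neq0$. The sequence for $j=-1$ shows that $H^0_{W,\sigma}$ is free. The sequence for $j=0$ shows that its reduction is $H^0_{W/\varpi,\sigma}$. So the pairing is perfect, because it is perfect modulo $\varpi$.

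Finally, a general $W$ is an iterated extension of a free representation and of representations over $\mb F$. This gives the vanishing in general.
\cqfd

\sssec{Proof of Corollary \ref{cor-A}}
The first claim is contained in Theorem \ref{thm-A}. For the second, write $W$ as a quotient of a free representation $W'$. By Theorem \ref{thm-A}, the functor $W\mapsto H^0_{W,\sigma}$ is exact and the other degrees vanish. So $H^0_{W',\sigma}$ is a nonzero free direct summand of $H^{0,\cusp}_{W'}$. Any character of the excursion algebra on $H^0_{W',\sigma}\otimes\ov E$ gives an $\ell$-adic parameter by \cite{VLaf}, and its reduction is $\sigma$.
\cqfd

\end{document}
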